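\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\def\eps{\varepsilon}
\def\NN{\mathbb{N}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cR{\mathcal{R}}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title{Poisson law for Cantor measures in an independent base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost every point of the middle-third Cantor set is Poisson
generic in base $2$, and that its orbit under doubling has Poissonian
correlations of all orders and exponentially distributed gaps. The same holds
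for every Gibbs measure in a base $p$ and every base $q$ multiplicatively
independent of $p$. We also show that Poisson genericity in one base never
implies it in another, not even for the bases $2$ and $4$. The main theorem is
obtained as a quenched law for hitting times.
\end{abstract}

\maketitle

\section{Introduction}

The way in which normality depends on the base is well understood. Cassels
\cite{Ca} and Schmidt \cite{S1} proved that almost every point of the
middle-third Cantor set is normal in base $2$. Normality in base $p$ implies
normality in base $q$ exactly when $p$ and $q$ are multiplicatively dependent,
that is, when $\log p/\log q\in\QQ$, and there is no other constraint on the
set of bases in which a number is normal \cite{S2,Po}. Host \cite{Ho} and
Hochman and Shmerkin \cite{HS} extended the theorem of Cassels and Schmidt to
large classes of measures.

A finer theory looks at the first $N$ points of the orbit $q^nx \bmod 1$ at
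the scale $1/N$, where a Poisson law takes the place of the law of large
numbers. It has two standard formulations. The first concerns spacings: by
Rudnick and Zaharescu \cite{RZ}, for Lebesgue almost every $x$ the orbit has
Poissonian correlations of all orders and exponential gaps. The second
concerns digits. Rudnick proposed to require that, for all $t>0$ and $i\ge0$,
\begin{equation}\label{eq:rudnick}
q^{-k}\,\#\left\{w\in\{0,\dots,q-1\}^k\colon
\begin{array}{l} w\text{ occurs exactly $i$ times in}\\
\text{the first $\lfloor tq^k\rfloor$ digits of }x\end{array}\right\}
\longrightarrow e^{-t}\frac{t^i}{i!}
\end{equation}
as $k\to\infty$. Peres and Weiss proved that Lebesgue almost every number is
\emph{Poisson generic}, a slightly stronger property recalled below, and that
\eqref{eq:rudnick} is strictly stronger than normality; see \cite{ABM}. Their
theorem has been extended to exponentially mixing measures \cite{ABCMPW} and
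studied for non-stationary product measures \cite{HP}. In these works the
measure is defined through the same digits whose statistics are observed.

It is natural to ask whether the theorem of Cassels and Schmidt survives at
this scale. Is almost every point of the Cantor set Poisson generic in base
$2$? Which bases can be separated by Poisson genericity? We recall questions
of this kind from Weiss's lectures on the subject, but have not located them
in print, and we know of no earlier answer. The usual proofs do not apply.
That of Peres and Weiss uses a bounded differences inequality, whereas a
change of one ternary digit affects the whole tail of the binary expansion.
That of Rudnick and Zaharescu uses orthogonality of characters, whereas the
Fourier transform of the Cantor measure does not tend to zero.

The closest results concern shrinking targets. After the work of Allen, Baker,
Chow and Yu \cite{ACY,ABCY}, of Dai, Li, Wang and Wu \cite{DLWW} and of Bandi
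\cite{Ba}, Chow and Yu \cite{CY} recently proved Velani's conjecture, a
zero--one law for the Cantor measure of the set where $\|2^nx\|<\psi(n)$
infinitely often. Such a law decides whether a given sequence of targets is
hit. Here we need the full distribution of the number of hits, over all
targets of size $1/N$ and for one fixed $x$.

Our approach comes from the quenched exponential law of Rousseau, Saussol and
Varandas \cite{RSV} for random subshifts. They run the recursion of Hirata,
Saussol and Vaienti \cite{HSV} along a sequence of different sample measures.
No single sample measure needs to give the target its correct mass: only the
sum over time matters, and a crude uniform bound suffices for the few terms
where decorrelation is unavailable. A second moment estimate then gives an
almost sure statement. We take as sample measures the laws of $q^nx$ given an
initial block of the base $p$ digits of $x$. They come with no mixing
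property, and we replace it by an arithmetic count of the times at which they
fail to be equidistributed.

The results are stated in Section~\ref{sec:statement}. In
Section~\ref{sec:general} we derive the Poisson laws from three hypotheses on
the sample measures. These are verified for Gibbs measures in
Section~\ref{sec:gibbs} and for measures built from many bases in
Section~\ref{sec:bases}. Section~\ref{sec:examples} contains examples,
including those which separate multiplicatively dependent bases.

\section{Statement of the main results}\label{sec:statement}

A \emph{base} is an integer at least $2$. Let $p$ be a base and let
$\Sigma\subset\{0,\dots,p-1\}^\NN$ be a topologically mixing subshift of
finite type, defined by a transition matrix on a set of at least two digits.
Let $\PP$ be the shift-invariant Gibbs measure of a H\"older potential on
$\Sigma$ (see \cite{Bo}). We call the law $\mu$ of $x=\sum_{i\ge1}d_ip^{-i}$,
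where $(d_i)$ has law $\PP$, a \emph{Gibbs measure in base $p$}. The Cantor
measure is the case $p=3$ with independent digits uniform on $\{0,2\}$.

Let $q$ be a second base and let $Tx=qx$ on $\TT=\RR/\ZZ$. We write $|\cdot|$
for Lebesgue measure. For a \emph{rectangle} $B=(s,t]\times[a,b)$ with
$s\ge0$, set
\[
Z_N(x,y,B)=\#\{n\in\NN\colon sN<n\le tN,\ T^nx\in y+[a/N,b/N)\}.
\]
Given disjoint rectangles $B_1,\dots,B_r$, we write $Z_N(x,y)$ for the vector
of these counts, and $Z$ for a vector of independent Poisson variables with
means $|B_1|,\dots,|B_r|$.

If $N=q^k$, $y\in q^{-k}\ZZ/\ZZ$ and $[a,b)=[0,1)$, we are counting
occurrences of a word of length $k$ in the base $q$ expansion of $x$.
Following Peres and Weiss, we call $x$ \emph{Poisson generic in base $q$} if
$Z_{q^k}(x,y)\to Z$ in law, for $y$ uniform on $q^{-k}\ZZ/\ZZ$ and all
disjoint rectangles of the form $(s,t]\times[0,1)$. This implies
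\eqref{eq:rudnick}. Whenever we assert that a number is not Poisson generic,
\eqref{eq:rudnick} already fails.

\begin{theorem}\label{thm:main}
Let $\mu$ be a Gibbs measure in base $p$ and let $q$ be multiplicatively
independent of $p$. For $\mu$-almost every $x$:
\begin{itemize}
\item[(a)] $x$ is Poisson generic in base $q$;
\item[(b)] for all disjoint rectangles $B_1,\dots,B_r$ and $y$ uniform on
$\TT$, the vector $Z_N(x,y)$ converges to $Z$ in law and with all moments, as
$N\to\infty$.
\end{itemize}
\end{theorem}

This is a \emph{quenched} statement, since $x$ is frozen and only the target
is random. Part (b) contains the usual spacing statistics. Let
$\langle z\rangle\in[-\frac12,\frac12)$ be the representative of $z\in\TT$.

\begin{corollary}\label{cor:gaps}
In the setting of Theorem~\ref{thm:main}, for $\mu$-almost every $x$, all
$r\ge2$ and all $f\in C_c(\RR^{r-1})$,
\[
\frac1N\sum_{\substack{1\le n_1,\dots,n_r\le N\\ \text{distinct}}}
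f\big(N\langle q^{n_2}x-q^{n_1}x\rangle,\dots,
N\langle q^{n_r}x-q^{n_1}x\rangle\big)\longrightarrow\int_{\RR^{r-1}}f .
\]
Moreover, for every $s>0$, the proportion of the gaps between the points
$Tx,\dots,T^Nx$ that are longer than $s/N$ tends to $e^{-s}$.
\end{corollary}

One may also freeze the target and let $x$ be random. Although $\mu$ is in
general singular and not $T$-invariant, its hitting times
$\tau_A(x)=\inf\{n\ge1\colon T^nx\in A\}$ behave like those of Lebesgue
measure.

\begin{theorem}\label{thm:hit}
In the setting of Theorem~\ref{thm:main}, let $y$ be any point that is not
periodic for $T$. If $x$ has law $\mu$, then $Z_N(x,y)\to Z$ in law for all
disjoint rectangles. In particular, for every $t\ge0$,
\[
\mu\left(x\colon \tau_{(y-\rho,y+\rho)}(x)>\frac{t}{2\rho}\right)\to e^{-t}
\quad\text{as }\rho\to0.
\]
\end{theorem}

Host's theorem suggests the following question, which our method does not
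answer.

\begin{question}
Does Theorem~\ref{thm:main}(a) hold for every measure that is invariant,
ergodic and of positive entropy under multiplication by $p$?
\end{question}

We now turn to the dependence on the base. The first result is the analogue of
the theorems of Schmidt \cite{S2} and Pollington \cite{Po}.

\begin{theorem}\label{thm:sets}
Let $\cR$ be a set of bases that is closed under multiplicative dependence.
The numbers that are Poisson generic in every base of $\cR$, and are not even
normal in any other base, form a set of Hausdorff dimension $1$.
\end{theorem}

For dependent bases the analogy with normality breaks down.

\begin{theorem}\label{thm:pairs}
For any two distinct bases $q$ and $q'$ there is a number that is Poisson
generic in base $q$ and not in base $q'$.
\end{theorem}

\section{Estimates for general measures and targets}\label{sec:general}

Fix $q$ and let $x$ be a random variable in $[0,1]$ with law $\mu$. In this
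section we assume only the following. There is $\gamma\in(0,1)$ such that for
every large $N$ one can find finitely valued random variables $x_0,\dots,x_N$,
with $x_0$ constant, and deterministic sets $E_0,\dots,E_N$ of at most
$N^{\gamma/4}$ integers each, satisfying (I)--(III) below. Here the
\emph{sample measure} $\mu_{m,n}$ is the conditional law of $T^nx$ given
$x_m$, and the conditions hold almost surely for all $0\le m\le n\le N$ and
all arcs $I\subset\TT$.
\begin{itemize}
\item[(I)] (approximation) $|x-x_m|\le Nq^{-m}$;
\item[(II)] (small arcs) $\mu_{m,n}(I)\le N^{-\gamma}$ if $|I|\le1/N$;
\item[(III)] (equidistribution at most times)
$\big|\mu_{m,n}(I)-|I|\big|\le N^{-8}$ if $n\notin E_m$.
\end{itemize}

\begin{proposition}\label{prop:general}
Under {\rm(I)--(III)}, the conclusions of Theorem~\ref{thm:main},
Corollary~\ref{cor:gaps} and Theorem~\ref{thm:hit} hold for $\mu$.
\end{proposition}

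Put $\ell=\lceil6\log_qN\rceil$. By (I),
\begin{equation}\label{eq:close}
d(T^ix,T^ix_m)\le N^{-5}\qquad\text{for }i\le m-\ell.
\end{equation}
The first lemma is the recursion of \cite[Section 3]{RSV}, with the same three
error terms, written for complex weights.

\begin{lemma}\label{lem:product}
Fix $R\ge1$. Let $U$ be a union of at most $R$ disjoint arcs, with
$|U|\le R/N$. Let $\phi_1,\dots,\phi_N$ be complex functions that vanish
outside $U$, are constant on each of these arcs, and satisfy $|1+\phi_n|\le1$.
Then
\[
\left|\EE\prod_{n=1}^N\big(1+\phi_n(T^nx)\big)
-\exp\sum_{n=1}^N\int_\TT\phi_n\right|
\le C_R\Big(N^{-\gamma/4}+N\sum_{j=1}^{\ell}|U\cap T^{-j}U|\Big).
\]
\end{lemma}

\begin{proof}
By (II), replacing $\phi_n$ by $0$ for all $n\in E_0$ changes both terms on
the left by $O(N^{-3\gamma/4})$. We make this replacement, and in the error
terms below the indices $i,n$ range over $\{1,\dots,N\}\setminus E_0$. For
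such indices the event $A_n=\{T^nx\in U\}$ has probability $O(1/N)$, by (III).

Write $f_n=\phi_n(T^nx)$, $a_n=\int\phi_n$ and $F_n=\prod_{i\le n}(1+f_i)$,
with $F_n=1$ for $n\le0$. We have $|F_n|\le1$, $|1+a_n|\le1$ and
\[
\EE F_n=(1+a_n)\,\EE F_{n-1}+\EE[F_{n-1}(f_n-a_n)].
\]
Also $\prod(1+a_n)=\exp\sum a_n+O(1/N)$, because $a_n=O(1/N)$. It therefore
suffices to bound $\sum_n|\EE[F_{n-1}(f_n-a_n)]|$.

Let $g=\lceil N^{1-\gamma/2}\rceil$, $m(n)=g\lfloor n/g\rfloor$ and
$n'=m(n)-\ell$. Replacing $F_{n-1}$ by $F_{n'}$ bounds the last sum by
$4G+H+4K$, where
\begin{gather*}
G=\sum_n\sum_{n'<i<n}\PP(A_i\cap A_n),\qquad
H=\sum_n\big|\EE[F_{n'}(f_n-a_n)]\big|,\\
K=|U|\sum_n\sum_{n'<i<n}\PP(A_i).
\end{gather*}
Since $n-n'\le g+\ell$, we have $K=O(g/N)=O(N^{-\gamma/2})$.

To bound $H$, fix $n$, put $m=m(n)$, and let $\tilde F$ be $F_{n'}$ evaluated
at $x_m$ instead of $x$. By \eqref{eq:close}, $\tilde F=F_{n'}$ unless some
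$T^ix$ with $i\notin E_0$ lies within $N^{-5}$ of an endpoint of one of the
arcs. By (III) this has probability $O(N^{-4})$. Since $\tilde F$ is a
function of $x_m$,
\[
|\EE[\tilde F(f_n-a_n)]|\le\EE\Big|\int\phi_n\,d\mu_{m,n}-a_n\Big|.
\]
The right side is $O(N^{-8})$ if $n\notin E_m$ and $O(N^{-\gamma})$ in any
case. There are $O(N^{\gamma/2})$ values of $m$, so
$H=O(N^{-3}+N^{\gamma/2+\gamma/4-\gamma})=O(N^{-\gamma/4})$.

In $G$, consider first the pairs with $j=n-i\le\ell$. The set $U\cap T^{-j}U$
is a union of $O(q^j)=O(N^6)$ disjoint arcs. Hence (III), applied to
$\mu_{0,i}$, gives
\[
\PP(A_i\cap A_n)\le|U\cap T^{-j}U|+O(N^{-2}).
\]
These pairs contribute at most $N\sum_{j\le\ell}|U\cap T^{-j}U|+O(\ell/N)$.
For the other pairs, note that $A_i$ is contained in the event
$\{d(T^ix_{i+\ell},U)\le N^{-5}\}$. This event is determined by $x_{i+\ell}$
and has probability $O(1/N)$, by \eqref{eq:close} and (III). Moreover, (II)
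and (III) give
\[
\sum_{i+\ell<n\le i+\ell+g}\mu_{i+\ell,n}(U)=O(g/N+N^{-3\gamma/4}).
\]
Summing over $i$, these pairs contribute $O(N^{-\gamma/2})$.
\end{proof}

Next comes the second moment estimate. Fix disjoint rectangles
$B_1,\dots,B_r$. Let $\lambda_N$ be either Lebesgue measure on $\TT$ or the
uniform measure on $N^{-1}\ZZ/\ZZ$. In both cases $\lambda_N(I)\le|I|+1/N$ for
every arc $I$. For $z\in\ZZ^r$ put
$P_N^x(z)=\lambda_N\{y\colon Z_N(x,y)=z\}$, and let $P$ be the law of $Z$.

\begin{lemma}\label{lem:variance}
We have $\EE\sum_z|P_N^x(z)-P(z)|^2=O(N^{-\gamma/4})$.
\end{lemma}

\begin{proof}
Write $e(t)=e^{2\pi it}$. For $\tau\in[0,1]^r$ let
\[
\Phi_N(\tau)=\int e(\tau\cdot Z_N(x,y))\,d\lambda_N(y),\qquad
\Phi(\tau)=\exp\sum_{j=1}^r|B_j|(e(\tau_j)-1).
\]
Choose an integer $R$ such that the rectangles lie in $(0,R]\times[-R,R)$, and
put $U_y=y+[-R/N,R/N)$. Then $e(\tau\cdot Z_N(x,y))$ is a product of the form
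considered in Lemma~\ref{lem:product}, with $RN$ in place of $N$, with $U=U_y$
cut into at most $2r+1$ arcs, and with
$\exp\sum\int\phi_n=\Phi(\tau)+O(1/N)$. If $U_y\cap U_{y'}=\emptyset$, the
same is true of $e(\tau\cdot Z_N(x,y)-\tau\cdot Z_N(x,y'))$, with
$U=U_y\cup U_{y'}$ and main term $|\Phi(\tau)|^2+O(1/N)$. The remaining pairs
$(y,y')$ have measure $O(1/N)$.

It remains to average the short returns. For $j\ge1$, Fubini's theorem gives
\begin{align*}
\iint|U_y\cap T^{-j}U_{y'}|\,d\lambda_N(y')\,d\lambda_N(y)&=O(N^{-2}),\\
\int|U_y\cap T^{-j}U_y|\,d\lambda_N(y)
&\le\frac{2R+1}{N}\,\big|\{u\colon d(T^ju,u)\le2R/N\}\big|=O(N^{-2}),
\end{align*}
since multiplication by $q^j-1$ preserves Lebesgue measure. Thus, uniformly in
$\tau$,
\[
\EE\,\Phi_N(\tau)=\Phi(\tau)+O(N^{-\gamma/4}),\qquad
\EE|\Phi_N(\tau)|^2=|\Phi(\tau)|^2+O(N^{-\gamma/4}).
\]
Hence $\EE|\Phi_N(\tau)-\Phi(\tau)|^2=O(N^{-\gamma/4})$. Integrate over $\tau$
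and use Parseval's identity.
\end{proof}

For the convergence of moments we must exclude large clusters.

\begin{lemma}\label{lem:cluster}
Almost surely, for all large $N$, every arc of length $1/N$ contains $T^nx$
for only $O(\log^2N)$ values of $n\le N$.
\end{lemma}

\begin{proof}
If $|I|\le2/N$ and $N$ is large, (II) and (III) give
$\sum_{n=m}^N\mu_{m,n}(I)\le3$ for every $m$. Let $S_k(I)$ be the number of
tuples $1\le n_1<\dots<n_k\le N$ with $n_{j+1}-n_j\ge\ell$ and $T^{n_j}x\in I$
for all $j$. Then $\EE S_1(I)\le3$.

Let $I^+$ be the closed $2N^{-5}$-neighbourhood of $I$. Fix
$n_1,\dots,n_{k-1}$ with $m=n_{k-1}+\ell\le N$. The event that
$d(T^{n_j}x_m,I)\le N^{-5}$ for all $j<k$ is determined by $x_m$. By
\eqref{eq:close}, it holds if all these $T^{n_j}x$ lie in $I$, and it forces
them to lie in $I^+$. Summing first over $n_k$, we get
$\EE S_k(I)\le3\,\EE S_{k-1}(I^+)$.

Take $|I|=1/N$ and $k=\lceil3\log_2N\rceil$. By induction $\EE S_k(I)\le3^k$.
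If $I$ is visited at least $6k\ell$ times, then
$S_k(I)\ge\binom{6k}{k}\ge6^k$, which has probability at most
$2^{-k}\le N^{-3}$. Cover $\TT$ by $N$ such arcs and apply the Borel--Cantelli
lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:general}]
Let $(N_j)$ be a sequence with $\sum N_j^{-\gamma/8}<\infty$. By
Lemma~\ref{lem:variance}, Markov's inequality and the Borel--Cantelli lemma,
almost surely
\begin{equation}\label{eq:rate}
\sup_z|P_{N_j}^x(z)-P(z)|\le N_j^{-\gamma/16}\quad\text{for all large }j,
\end{equation}
for each finite family of disjoint rectangles with rational corners.

Taking $N_j=q^j$ and the discrete measures $\lambda_N$ gives
Theorem~\ref{thm:main}(a) for rational time intervals. Other intervals follow
by approximation, since for every $x$ the mean count in $(s,t]\times[0,1)$ is
$t-s+O(1/N)$.

For (b), take Lebesgue measure and $N_j=\lceil j^{16/\gamma}\rceil$. By
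Lemma~\ref{lem:cluster}, the counts in a fixed rectangle are $O(\log^2N)$
uniformly in $y$. With \eqref{eq:rate}, this shows that each of their moments
is bounded along $(N_j)$. Now let $B$ be any rectangle. Choose rational
rectangles $B^-$, with closure in the interior of $B$, and $B^+$, sufficiently
large. Since $N_{j+1}/N_j\to1$, for large $j$ and $N_j\le N<N_{j+1}$ we have
\[
Z_{N_j}(x,y,B^-)\le Z_N(x,y,B)\le Z_{N_j}(x,y,B^+).
\]
The difference of the first two terms has mean tending to $|B|-|B^-|$, which
can be made arbitrarily small. This gives joint convergence in law for
arbitrary disjoint rectangles, along all $N$. The second inequality bounds all
moments, so they converge too.

We deduce Corollary~\ref{cor:gaps}. By (b), the $r$-th factorial moment
measure of the point process $(N\langle T^nx-y\rangle)_{n\le N}$ converges to
Lebesgue measure on boxes, hence vaguely. Test it against
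$f_0(t_1)f(t_2-t_1,\dots,t_r-t_1)$, where $f_0\in C_c(\RR)$ has integral $1$.
For large $N$ the result is exactly the correlation sum. Next, if
$g_1,\dots,g_N$ are the lengths of the gaps, then
\[
\frac1N\sum_i(Ng_i-s)_+
=\big|\{y\colon Z_N(x,y,(0,1]\times[0,s))=0\}\big|\to e^{-s}.
\]
These functions of $s$ are convex, so their right derivatives
$-\frac1N\#\{i\colon Ng_i>s\}$ converge to $-e^{-s}$.

Finally, let $y$ be non-periodic. For each fixed $j$, the set
$U_y\cap T^{-j}U_y$ is empty when $N$ is large. For all $j$ its measure is at
most $|U_y|^2+q^{-j}|U_y|$, because $T^{-j}U_y$ has period $q^{-j}$. So the
error in Lemma~\ref{lem:product} tends to $0$, and
$\EE\,e(\tau\cdot Z_N(x,y))\to\Phi(\tau)$. This is the first assertion of
Theorem~\ref{thm:hit}. The second follows by taking
$N=\lfloor1/(2\rho)\rfloor$ and rectangles slightly larger and slightly
smaller than $(0,t]\times[-\frac12,\frac12)$.
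\end{proof}

\section{Proofs for the Gibbs measures}\label{sec:gibbs}

In this section $p$ and $q$ are multiplicatively independent, and constants
may depend on $p$, $q$ and the Gibbs measure. The main point is (III). We show
that the Fourier transform is small at frequencies with many nonzero digits in
base $p$, and that along a geometric progression of ratio $q$ there are very
few exceptions.

This route goes back to \cite{Ca,S1} and underlies the work on dyadic
approximation cited above; a division into good and bad times appears in
\cite{ABCY}. Cutting an expansion at a long run of zeros is the device of
Senge and Straus \cite{SS} and Stewart \cite{St}, and the persistence of such
runs for nearby exponents recalls the triangles in \cite{Ta}. We need a count
that is uniform in the initial term of the progression, and we prove it
directly. We have not compared it with the estimates of \cite{CY}, and claim
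no priority for it.

An \emph{expansion} of an integer $X$ is a finite sum
$X=\sum_{i\ge0}b_ip^i$ with integer digits $|b_i|<p$. The \emph{weight}
$\wt(X)$ is the least number of nonzero digits in an expansion. In any
expansion, the digits below position $s$ contribute less than $p^s$ in
absolute value. In particular, an expansion with a nonzero digit represents a
nonzero integer. Fix integers $L,N\ge2$.

\begin{lemma}\label{lem:split}
Let $s\ge0$ and $g\ge(L+1)(L+2)$ be integers. Let $X=X'+X''$, $Y$, $u$, $v$ be
integers with
\[
|X'|\le p^s,\quad p^{s+2g}\mid X'',\quad \wt(Y)\le L,\quad
|u|\le p^g,\quad |v|\le p^L,\quad |uX-vY|\le p^g.
\]
Then $Y=Y'+Y''$ for integers $Y',Y''$ with $vY''=uX''$ and
$\wt(Y')+\wt(Y'')\le\wt(Y)$.
\end{lemma}

\begin{proof}
The range $[s+g,s+2g)$ contains $L+1$ disjoint intervals of length $L+2$. A
minimal expansion of $Y$ vanishes on one of them, say $[t,t+L+2)$. Let $Y'$ be
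its part below position $t$ and $Y''$ the rest. Then $uX''-vY''$ is divisible
by $p^{t+L+2}$, while
\[
|uX''-vY''|\le p^g+p^{s+g}+p^{t+L}\le3p^{t+L}<p^{t+L+2}.
\]
Hence it is zero.
\end{proof}

For $0<\lambda\le L$ and $\xi\in\QQ^*$, consider the integers $n\in[0,N]$ such
that $k\xi q^n$ is an integer of weight at most $\lambda$ for some integer
$1\le k\le p^L$. Let $\Psi(\lambda)$ be the maximum over $\xi$ of their
number. Clearly $\Psi(\lambda)=0$ for $\lambda<1$.

\begin{lemma}\label{lem:halving}
We have $\Psi(\lambda)\le CL^3+CL\log N\cdot\Psi(\lambda/2)$.
\end{lemma}

\begin{proof}
By multiplicative independence, some real linear combination $\chi$ of the
valuations at the primes dividing $pq$ satisfies $\chi(p)=0$ and $\chi(q)=1$.
It is a homomorphism from $\QQ^*$ to $\RR$, and $|\chi(a)|\le C_0\log_p|a|$
for all nonzero integers $a$.

Fix $\xi$ and let $E$ be the set to be counted. For $n\in E$ choose $k_n$ and
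a minimal expansion of $X_n=k_n\xi q^n$. Suppose that its nonzero digits span
$S$ consecutive positions. Then $X_n$ is a power of $p$ times an integer of
modulus less than $p^S$. With $n_*=-\chi(\xi)$ we get
\[
|n-n_*|=|\chi(X_n)-\chi(k_n)|\le C_0(S+L).
\]

Let $D\ge C_1L^3$ with $C_1$ large, and put $g=\lfloor D/(8C_0L)\rfloor$, so
that $g\ge(L+1)(L+2)$. If $n\in E$ and $|n-n_*|\ge D$, then $S\ge D/(2C_0)$.
Thus two consecutive nonzero digits are separated by at least $S/L-1\ge2g$
zeros. Cutting there gives $X_n=X'+X''$ as in Lemma~\ref{lem:split}, with both
parts nonzero. Take any $m\in E$ with
\begin{equation}\label{eq:near}
n\le m\le n+\frac{g}{2\log_pq},
\end{equation}
and put $u=k_mq^{m-n}\le p^{L+g/2}\le p^g$ and $v=k_n$. Then $uX_n=vX_m$, so
Lemma~\ref{lem:split} splits $X_m$ into the two integers
\[
k_m\,\frac{X'}{k_nq^n}\,q^m\qquad\text{and}\qquad
k_m\,\frac{X''}{k_nq^n}\,q^m ,
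\]
one of which has weight at most $\lambda/2$. The two fractions are nonzero and
do not depend on $m$. So at most $2\Psi(\lambda/2)$ elements of $E$ satisfy
\eqref{eq:near}.

Starting each time from the least uncovered element, we cover
$\{n\in E\colon D\le|n-n_*|<2D\}$ by $O(D/g)=O(L)$ intervals of the form
\eqref{eq:near}. Since $|n-n_*|$ ranges over an interval of length at most
$N$, this set is nonempty for only $O(\log N)$ of the values $D=2^jC_1L^3$,
$j\ge0$. The remaining elements of $E$ number $O(L^3)$.
\end{proof}

\begin{lemma}\label{lem:count}
Let $N$ be large and $L=\lceil\log^2N\rceil$. For every real $\theta\ge1$,
there are at most $\exp(C(\log\log N)^2)$ integers $n\in[0,N]$ such that
$|k\theta q^n-X|\le\frac12$ for some integers $k$ and $X$ with $1\le k\le p^L$
and $\wt(X)\le L$.
\end{lemma}

\begin{proof}
Iterating Lemma~\ref{lem:halving} $\lfloor\log_2L\rfloor+1$ times gives
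$\Psi(L)\le\exp(C(\log\log N)^2)$.

Let $E$ be the set to be counted, and choose $k_n$ and $X_n$ for each
$n\in E$. Let $D\ge C_2L^3$ with $C_2$ large, let $n\in E\cap[D,2D)$, and put
$g=\lfloor D\log_pq/(8L)\rfloor$. Since $X_n\ge q^D$, the top digit of a
minimal expansion of $X_n$ has position at least $D\log_pq-1$. Below it there
is therefore a run of $2g$ zeros. Cutting there gives $X_n=X'+X''$ with
$X''\ne0$.

For $m\in E$ satisfying \eqref{eq:near}, and $u,v$ as before, we have
$|uX_n-vX_m|\le(u+v)/2\le p^g$. By Lemma~\ref{lem:split}, $k_m\xi q^m$ is an
integer of weight at most $L$, where $\xi=X''/(k_nq^n)$. So there are at most
$\Psi(L)$ such $m$. The same covering as before gives
$\#E\le CL^3+CL\log N\cdot\Psi(L)$.
\end{proof}

We pass to the Fourier transform. For an admissible word $v$, possibly empty,
let $\mu^v$ be the conditional law of $\sum_{i\ge1}d_{|v|+i}\,p^{-i}$ given
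that $(d_i)$ begins with $v$. The next proof uses the familiar cancellation
between two inverse branches, in a much simpler setting than that of
\cite{Do}.

\begin{lemma}\label{lem:fourier}
There are $C,c>0$, $\gamma_0\in(0,1]$ and an integer $\Delta\ge1$ such that,
for every $v$,
\begin{itemize}
\item[(i)] $\mu^v(I)\le C|I|^{\gamma_0}$ for every interval $I$;
\item[(ii)] $|\int e(\xi x)\,d\mu^v(x)|\le Ce^{-c\wt(X)}$ whenever $\xi>0$ and
$X$ is an integer nearest to $\Delta\xi$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the standard description of Gibbs measures \cite{Bo}. There is a
positive H\"older function $\psi$ on $\Sigma$ such that the operator
$\cL f(\omega)=\sum_a\psi(a\omega)f(a\omega)$, summed over admissible digits,
fixes the constants and preserves $\PP$-integrals. Let $\psi_n$ be the product
of $\psi$ along $n$ steps of the shift. There are $\beta\in(0,1)$ and
$C_3\ge1$ such that
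\[
|\psi_n(w\omega)-\psi_n(w\omega')|\le C_3\beta^j\psi_n(w\omega)
\]
whenever $|w|=n$ and $\omega,\omega'$ share their first $j\ge1$ digits. Let
$|f|_\beta$ be the supremum of $|f(\omega)-f(\omega')|/\beta^j$ over such
$\omega,\omega',j$, and set
\[
\|f\|_*=\max\big(\|f\|_\infty,\ |f|_\beta/(2C_3)\big).
\]
Given the initial word $v$, the shifted sequence has density
$f_v=\cL^{|v|}1_{[v]}/\PP[v]$ with respect to $\PP$. The distortion bound and
the Gibbs property give $\sup_v\|f_v\|_*<\infty$.

By mixing there is $n$ for which every point has at least two preimages under
the $n$-th power of the shift. Then $\sup\psi_n<1$, so the measures of
cylinders decay exponentially in their length. This proves (i).

For (ii), let $\cL_tf=\cL(e(td_1)f)$ and $t_i=\xi p^{-i}$. Then
\begin{equation}\label{eq:twisted}
\int e(\xi x)\,d\mu^v(x)
=\lim_{n\to\infty}\int\cL_{t_n}\cdots\cL_{t_1}f_v\,d\PP .
\end{equation}
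A product $\cM$ of $n$ such operators has the form
$\cM f(\omega)=\sum_{|w|=n}\psi_n(w\omega)\zeta_wf(w\omega)$ with
$|\zeta_w|=1$. Therefore
\begin{equation}\label{eq:LY}
\|\cM f\|_\infty\le\|f\|_\infty,\qquad
|\cM f|_\beta\le C_3\|f\|_\infty+\beta^n|f|_\beta .
\end{equation}
Put $\eta=2-2\cos(\pi/(p+1))\in(0,1]$ and fix $n_1$ with
$2C_3\beta^{n_1}\le\eta/2$. For $n\ge n_1$, \eqref{eq:LY} gives
$|\cM f|_\beta/(2C_3)\le\frac34\|f\|_*$, and hence $\|\cM f\|_*\le\|f\|_*$.

By mixing there are two distinct admissible words $w_1,w_2$ of the same
length, with the same first digit and the same last digit. Let $\Delta$ be the
absolute difference of the integers they represent in base $p$. Choose a word
$u$ of length $n_1$ that can precede them. For each digit $a$ of $\Sigma$
choose a word $z_a$, of length independent of $a$, such that $w_1z_aa$ is
admissible. Let $n_2=|uw_1z_a|$.

Call $i\ge1$ \emph{active} if $\Delta\xi p^{-i}$ is at distance at least
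$1/(p+1)$ from $\ZZ$. Let $i\ge2n_2$ be active. Let $\cM$ be the product of
$n_2$ consecutive factors of \eqref{eq:twisted}, placed so that in the word
$uw_1z_a$ the last digit of $w_1$ corresponds to $t_i$. If $\omega$ begins
with $a$, the phases $\zeta,\zeta'$ of the branches $uw_1z_a$ and $uw_2z_a$
have ratio $e(\pm\Delta\xi p^{-i})$. Thus
\[
|\zeta f(uw_1z_a\omega)+\zeta'f(uw_2z_a\omega)|
\le(2-\eta)\|f\|_\infty+\beta^{n_1}|f|_\beta\le(2-\eta/2)\|f\|_* .
\]
Both branches carry a coefficient $\psi_{n_2}\ge\delta:=(\min\psi)^{n_2}$, so
$\|\cM f\|_\infty\le(1-\delta\eta/2)\|f\|_*$. The norm of $\cM$ is therefore
at most $\max(\frac34,1-\delta\eta/2)<1$.

Let $A$ be the number of active indices. We can select at least $A/(2n_2)-1$
of them that are at least $2n_2$ and are $2n_2$ apart. The corresponding
blocks are preceded and separated by products of at least $n_1$ factors, which
have norm at most $1$. So \eqref{eq:twisted} is $O(e^{-c'A})$ for some $c'>0$.

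Finally, write $\Delta\xi p^{-i}=X_i+\eps_i$ with $X_i\in\ZZ$,
$|\eps_i|\le\frac12$ and $X_0=X$. The integers
$b_i=X_i-pX_{i+1}=p\eps_{i+1}-\eps_i$ satisfy $|b_i|\le(p+1)/2<p$ and form an
expansion of $X$. If $i\ge1$ and $b_i\ne0$, then $i$ or $i+1$ is active. Hence
$\wt(X)\le2A+1$.
\end{proof}

\begin{lemma}\label{lem:equi}
Let $\eps>0$ and $N\ge N_0(\eps)$. For every $\theta\ge1$ there is a set $E$
of at most $N^\eps$ integers such that
\[
\big|\mu^v\{x\colon\theta q^nx\bmod1\in I\}-|I|\big|\le N^{-9}
\]
for all integers $n\in[0,N]\setminus E$, all admissible words $v$ and all arcs
$I$.
\end{lemma}

\begin{proof}
Let $E$ be the set counted in Lemma~\ref{lem:count}. For large $N$ we have
$\Delta N^{10}\le p^L$. So for $n\notin E$ and $1\le k\le N^{10}$,
Lemma~\ref{lem:fourier} gives
$|\int e(k\theta q^nx)\,d\mu^v|\le Ce^{-c\log^2N}$. By the Erd\H os--Tur\'an
inequality, every probability measure $\nu$ on $\TT$ satisfies
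\[
\sup_I\big|\nu(I)-|I|\big|\le C\Big(\frac1M+\sum_{k=1}^M\frac{|\hat\nu(k)|}k\Big).
\]
Take $M=N^{10}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, Corollary~\ref{cor:gaps} and
Theorem~\ref{thm:hit}]
By Proposition~\ref{prop:general} it suffices to check (I)--(III), which we do
with $\gamma=\gamma_0/2$. Given $m$, let $k$ be the largest integer with
$p^k\le q^m$, and set $x_m=\sum_{i\le k}d_ip^{-i}$ and
$\theta_m=q^mp^{-k}\in[1,p)$. Then $x_0=0$ and $|x-x_m|\le pq^{-m}$, which
gives (I). The measure $\mu_{m,n}$ is a translate of the image of $\mu^v$
under multiplication by $\theta_mq^{n-m}$, where $v=d_1\dots d_k$. So (III) is
Lemma~\ref{lem:equi} with $\eps=\gamma/4$.

The preimage of an arc $I$ under multiplication by $\theta_n$ meets $[0,1]$ in
$O(1)$ intervals of length at most $|I|$. Thus
$\mu_{n,n}(I)\le C|I|^{\gamma_0}$ by Lemma~\ref{lem:fourier}(i). Since
$\mu_{m,n}$ is an average of measures $\mu_{n,n}$, this gives (II).
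\end{proof}

\section{Numbers with a prescribed set of bases}\label{sec:bases}

We prove Theorem~\ref{thm:sets} by alternating between bases over very long
stretches, as in \cite{S2,Po}. The uniformity in $\theta$ in
Lemma~\ref{lem:equi} is what makes this possible.

\begin{proof}[Proof of Theorem~\ref{thm:sets}]
If $\cR$ contains every base, Lebesgue almost every number works. Otherwise,
let $(p_j)_{j\ge1}$ list the bases outside $\cR$, each infinitely often. Fix
$\alpha\in(0,1)$. For each base $p$ choose a non-uniform probability vector
$\pi_p$ on $\{0,\dots,p-1\}$ with entries in $(0,p^{-\alpha}]$.

We build random nested closed intervals, starting from $J_0=[0,1]$. At stage
$j$, let $a_j$ be the least integer with $p_j^{-a_j}\le|J_{j-1}|/2$. The first
step of the stage passes to the leftmost $p_j$-adic interval of generation
$a_j$ inside $J_{j-1}$. The next steps choose the base $p_j$ digits in
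positions $a_j+1,\dots,b_j$ independently with law $\pi_{p_j}$, ending at an
interval $J_j$. The integers $b_j\ge(j+1)a_j$ will be fixed below. Let $x$ be
the point common to all the $J_j$. At each step the possible intervals have
disjoint interiors and the same deterministic length.

Put $Q_j=\prod_{i\le j}2p_i$. Each step of stage $i$ divides the length by at
most $2p_i$, and each choice of a digit has probability at most
$p_i^{-\alpha}$. Condition on an interval $J$ of the construction, and let $I$
be an interval with $|J_j|<|I|\le|J|$. Consider the last step whose length
$\rho$ is at least $|I|$. Then $\rho\le Q_j|I|$, and $I$ meets at most three
intervals of that step, each of conditional probability at most
$Q_j(\rho/|J|)^\alpha$. Hence
\begin{equation}\label{eq:frostman}
\PP(x\in I\mid J)\le3Q_j^2\,(|I|/|J|)^\alpha .
\end{equation}

Let $q\in\cR$; it is multiplicatively independent of every $p_i$. Given $N$,
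define $j=j(N)$ by $|J_j|<q^{-2N}\le|J_{j-1}|$. Let $x_m$ be the left endpoint
of the last interval of the construction whose length is at least $q^{-m}$. We
claim that (I)--(III) hold with $\gamma=\alpha/2$ provided $N\ge N_1(q,j)$,
for a threshold $N_1(q,j)$ that does not depend on the sequence $(b_i)$.

The interval defining $x_m$ has length at most $Q_jq^{-m}$, which gives (I).
If $|I|=1/N$, the part of $T^{-n}I$ in the interval defining $x_n$ is covered
by $2Q_j$ intervals of length $q^{-n}/N\ge q^{-2N}$. By \eqref{eq:frostman},
$\mu_{n,n}(I)\le6Q_j^3N^{-\alpha}$, and (II) follows by averaging.

For (III), fix $m$ and $i\le j$, and consider the $n\in[m,N]$ with
$|J_i|<q^{-n}\le|J_{i-1}|$. Put into $E_m$ those with $q^{-n}>p_i^{-a_i}$ or
$q^n|J_i|>N^{-9}$; there are $O(\log(p_iN))$ of them. For the others,
condition on the smaller of two intervals: the one defining $x_m$, and the
first one of stage $i$. This is a $p_i$-adic interval whose generation $k$
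depends only on $m$ and $i$, and $q^np_i^{-k}\ge1$. Extend the random digits
of stage $i$ to an infinite independent sequence. Then $q^nx$ lies within
$N^{-9}$ of a constant plus $q^np_i^{-k}x'$, where $x'$ has independent base
$p_i$ digits with law $\pi_{p_i}$. Apply Lemma~\ref{lem:equi} to the law of
$x'$, with $\eps=\gamma/8$ and with $\theta$ the least of these numbers
$q^np_i^{-k}$. After adding at most $N^{\gamma/8}$ values to $E_m$, we get
$|\mu_{m,n}(I)-|I||\le3N^{-9}$ for all arcs. Summing the numbers of exceptions
over $i\le j$ proves the claim.

Now choose the $b_j$ inductively so large that, for $j\ge2$,
\[
2^{b_{j-1}}\ge Q_j^{2j}\qquad\text{and}\qquad
b_{j-1}\ge2jN_1(q,j)\quad\text{for all }q\in\cR,\ q\le j.
\]
Fix $q\in\cR$. For large $N$ we have $j=j(N)\ge q$. Then
$q^{-2N}\le|J_{j-1}|\le2^{-b_{j-1}}$ gives $N\ge b_{j-1}/(2j)\ge N_1(q,j)$. By
Proposition~\ref{prop:general}, $x$ is almost surely Poisson generic in every
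base of $\cR$.

For $j\ge2$ and $|J_j|<|I|\le|J_{j-1}|$, \eqref{eq:frostman} gives
$\PP(x\in I)\le3|I|^{\alpha-1/j}$. So the law of $x$ has no atoms, and every
set of full measure has dimension at least $\alpha$. If $p\notin\cR$, then
along the stages with $p_j=p$ the frequencies of the first $b_j$ base $p$
digits of $x$ converge to $\pi_p$ in probability, hence almost surely along a
subsequence. Thus $x$ is almost surely not normal in base $p$. Letting
$\alpha\to1$ completes the proof.
\end{proof}

\section{Examples}\label{sec:examples}

We first illustrate the theorems and the role of their assumptions.

\begin{example}
Almost every point of the middle-third Cantor set is Poisson generic in every
base that is not a power of $3$. In the remaining bases it is not normal, so
multiplicative independence cannot be dropped. Theorem~\ref{thm:main} also
shows that a number whose binary digits are tosses of a biased coin, with both
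outcomes possible, is almost surely Poisson generic in base $10$.
\end{example}

\begin{example}
Theorem~\ref{thm:hit} fails at the fixed point $y=0$. Every visit to
$[1/N,q/N)$ is followed at once by a visit to $[q/N,q^2/N)$. Over any time
interval the second count is thus at least the first minus one, and the two
cannot converge to independent Poisson variables.
\end{example}

For multiplicatively independent bases, Theorem~\ref{thm:pairs} follows from
Theorem~\ref{thm:sets}, because \eqref{eq:rudnick} implies normality. The last
two examples settle the dependent bases. They have only local dependence, so
the method of Peres and Weiss \cite{ABM} applies, in the following form.

Let the base $b$ digits $(d_i)$ of $x$ be random. Suppose that $\NN$ is
partitioned into \emph{classes} whose families of digits are mutually
independent, and that every class meeting $[1,N]$ has $O(\log^2N)$ elements.
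Let $q$ be a power of $b$. Given $k$, let $W_n$ be the word formed by the base
$q$ digits in positions $n+1,\dots,n+k$. For a set of integers
$\Lambda_k\subset[1,Cq^k]$, let $V_k$ be the proportion of words of length $k$
that do not occur among the $W_n$, $n\in\Lambda_k$, and set
\[
M_k(w)=\sum_{n\in\Lambda_k}\PP(W_n=w).
\]

\begin{lemma}\label{lem:local}
Suppose that $\PP(W_n=w)$ and $\PP(W_n=W_m)$ are $O(e^{-ck})$ for some $c>0$,
uniformly in $w$ and in distinct $n,m\in\Lambda_k$. Then almost surely
$V_k-q^{-k}\sum_we^{-M_k(w)}\to0$.
\end{lemma}

\begin{proof}
Write $n\sim m$ if some class meets the positions of both $W_n$ and $W_m$.
Each $n$ is related to $O(k^4)$ indices. The Chen--Stein bound for a
dependency graph \cite[Theorem 6.23]{JLR} shows that the probability that $w$
does not occur differs from $e^{-M_k(w)}$ by at most
\[
\sum_{n\sim m}\PP(W_n=w)\PP(W_m=w)+\sum_{n\sim m,\ n\ne m}\PP(W_n=W_m=w).
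\]
The average of this over $w$ is $O(k^4e^{-ck})$. Next, $V_k$ depends on
$O(q^k)$ classes, and resampling one of them changes it by $O(k^3q^{-k})$. By
the Efron--Stein inequality its variance is $O(k^6q^{-k})$. This is summable,
so $V_k-\EE V_k\to0$ almost surely.
\end{proof}

By Kallenberg's criterion \cite[Proposition 1]{ABM}, whose condition on the
means holds for every $x$, a number is Poisson generic in base $q$ as soon as
$V_k\to e^{-|S|}$ for $\Lambda_k=\NN\cap q^kS$ and every finite union $S$ of
bounded intervals with rational endpoints. Removing $o(q^k)$ elements from
$\Lambda_k$ does not affect the limit.

Two distinct dependent bases can be written $q=b^s$ and $q'=b^r$ with
$r\ne s$. We distinguish whether or not $s$ divides $r$.

\begin{example}\label{ex:copy}
Suppose that $s\nmid r$, as for $q=4$ and $q'=2$. Choose $k_j\to\infty$ and
integers $D_j=r(q')^{k_j}+O(1)$ with $D_j\equiv r\pmod{rs}$ and
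$D_{j+1}>3D_j$. Then $r\mid D_j$ and $s\nmid D_j$. Let the base $b$ digits be
independent and uniform, except that
\[
d_{i+D_j}=d_i\qquad\text{for }D_j<i\le2D_j .
\]
The classes have one or two elements.

In base $q$, remove from $\Lambda_k$ the indices $n<2k$. No remaining word
$W_n$ uses two positions of the same class, so it is uniformly distributed,
and $M_k(w)\to|S|$ uniformly in $w$. For $n\ne m$, the equality $W_n=W_m$
consists of $sk$ equations between base $b$ digits. Each relates two different
classes, because $s\nmid D_j$, and each class occurs in at most two of them.
At least $sk/3$ of the equations thus involve pairwise disjoint classes, and
$\PP(W_n=W_m)\le q^{-k/3}$. By Lemma~\ref{lem:local}, $x$ is almost surely
Poisson generic in base $q$.

In base $q'$ the copy is aligned with the digits. All but $O(k_j)$ of the
words of length $k_j$ that occur in the first $3(q')^{k_j}$ digits already
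occur in the first $2(q')^{k_j}$. So \eqref{eq:rudnick} with $i=0$ cannot hold
for both $t=2$ and $t=3$.
\end{example}

\begin{example}\label{ex:riesz}
Suppose that $s\mid r$, as for $q=2$ and $q'=4$. Changing notation, we take
$b=q$ and $q'=q^r$ with $r\ge2$. We give long words a bias that depends on
their position modulo $r$ and averages to zero.

Let $\ell$ be a large multiple of $2r$. Define $a$ by $q^{a-1}<4\ell\le q^a$,
and let $v=10\dots0$ have length $a$. Call a word $z=z_1\dots z_{4\ell}$
\emph{marked} if, among the positions $2,\dots,2\ell+2$, an occurrence of $v$
starts at $\ell+2$ and nowhere else. This does not involve $z_1$ or
$z_{4\ell}$. Since $v$ cannot overlap itself, a uniform word is marked with
probability at least $q^{-a}(1-2\ell q^{-a})\ge1/(8q\ell)$. Put
$\kappa=1_{\{0\}}-1_{\{1\}}$ and
\[
\phi(z)=\tfrac12\,\kappa(z_1)\kappa(z_{4\ell})\,1_{\{z\text{ is marked}\}},
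\qquad \phi_i(d)=\phi(d_{i+1}\dots d_{i+4\ell}),\qquad c_i=\cos\frac{2\pi i}r .
\]
By the definition of marking,
\begin{equation}\label{eq:disjoint}
\phi_i\phi_{i'}=0\qquad\text{for }0<|i-i'|\le\ell .
\end{equation}

For an interval $J$ of positions, consider $\prod_i(1+c_i\phi_i)$, the product
over all $i$ with $(i,i+4\ell]\subset J$. The first digit of $J$ appears in at
most one factor, through the mean zero function $\kappa$, and so does the
last. Averaging over these digits in turn shows that the product is a
probability density with respect to the uniform measure, and that its marginal
on a subinterval is given by the same formula.

Let $\ell$ run through a sequence of large multiples of $2r$ that at least
doubles at each step. For each such $\ell$, fill the zone
$(q^{4\ell},rq^{9\ell/2}]$ with as many consecutive blocks of length $\ell^2$
as fit, and give each block the law just described. The zones are disjoint.
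Let all other digits be uniform, and let the blocks and the other digits be
mutually independent. Given all earlier digits, a digit takes any value with
probability at most $3/(2q)\le3/4$. So Lemma~\ref{lem:local} applies in both
bases.

Consider words of length $k$ in base $q$. The zones with $5\ell<k$ lie in
$[1,rq^{9k/10}]$, and we remove this range from $\Lambda_k$. The zones with
$4\ell>k$ do not disturb the uniform law of $W_n$. At most one zone has
$4\ell\le k\le5\ell$. There we remove the $O(q^k/k)$ indices whose word
straddles an end of a block. For a word inside a block, \eqref{eq:disjoint}
gives
\begin{equation}\label{eq:bias}
\PP(W_n=w)=q^{-k}\Big(1+\sum_{i=0}^{k-4\ell}c_{n+i}\,\phi_i(w)\Big).
\end{equation}
The sum in parentheses has modulus at most $\frac12$, and it cancels over any
$r$ consecutive values of $n$. Only $O(q^k/k^2)$ blocks are involved, so
$M_k(w)\to|S|$ uniformly in $w$. Thus $x$ is almost surely Poisson generic in
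base $q$.

In base $q'$, consider the words made of $k=9\ell/2$ base $q$ digits, at the
first $(q')^{k/r}=q^k$ positions. All but $o(q^k)$ of them lie inside a block
of the zone of $\ell$, and we remove the others. Now \eqref{eq:bias} is used
only with $r\mid n$, so the expected number of occurrences of $w$ is
$1+h(w)+o(1)$, uniformly in $w$, where
\[
h=\sum_{i=0}^{\ell/2}c_i\phi_i .
\]
For uniform $w$, the function $h$ has mean zero and $|h|\le\frac12$. By
\eqref{eq:disjoint}, keeping only the terms with $r\mid i$, its mean square is
at least
\[
\frac{\ell}{2r}\cdot\frac1{q^2}\cdot\frac1{8q\ell}=\frac1{16rq^3}.
\]
Since $e^{-h}\ge1-h+h^2/4$, Lemma~\ref{lem:local} shows that, almost surely,
the proportion of missing words has lower limit at least
$e^{-1}(1+1/(64rq^3))$ along these lengths. So \eqref{eq:rudnick} fails in
base $q'$ for $t=1$ and $i=0$.
\end{example}

Examples~\ref{ex:copy} and~\ref{ex:riesz} complete the proof of
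Theorem~\ref{thm:pairs}.

\begin{thebibliography}{99}

\bibitem{ABCY} D. Allen, S. Baker, S. Chow and H. Yu, \emph{A note on dyadic
approximation in Cantor's set}, arXiv:2204.09452.

\bibitem{ACY} D. Allen, S. Chow and H. Yu, \emph{Dyadic approximation in the
middle-third Cantor set}, arXiv:2005.09300.

\bibitem{ABCMPW} N. \'Alvarez, V. Becher, E. Cesaratto, M. Mereb, Y. Peres and
B. Weiss, \emph{Poisson genericity in numeration systems with exponentially
mixing probabilities}, arXiv:2411.04116.

\bibitem{ABM} N. \'Alvarez, V. Becher and M. Mereb, \emph{Poisson generic
sequences}, arXiv:2202.01632.

\bibitem{Ba} P. Bandi, \emph{Averaged Fourier estimates and dyadic
approximation on the Cantor set}, arXiv:2606.27034.

\bibitem{Bo} R. Bowen, \emph{Equilibrium states and the ergodic theory of
Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem{Ca} J. W. S. Cassels, \emph{On a problem of Steinhaus about normal
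numbers}, Colloq. Math. 7 (1959).

\bibitem{CY} S. Chow and H. Yu, \emph{On a conjecture of Velani},
arXiv:2610.28839.

\bibitem{DLWW} X.-R. Dai, B. Li, B. Wang and Y.-F. Wu, \emph{Metric results
for dyadic approximation on the middle-third Cantor set}, arXiv:2606.25305.

\bibitem{Do} D. Dolgopyat, \emph{On decay of correlations in Anosov flows},
Ann. of Math. 147 (1998).

\bibitem{HSV} M. Hirata, B. Saussol and S. Vaienti, \emph{Statistics of return
times: a general framework and new applications}, Comm. Math. Phys. 206
(1999).

\bibitem{HP} M. Hochman and N. Paviato, \emph{A threshold for Poisson behavior
of non-stationary product measures}, preprint, 2025.

\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Equidistribution from fractal
measures}, Invent. Math. 202 (2015).

\bibitem{Ho} B. Host, \emph{Nombres normaux, entropie, translations}, Israel
J. Math. 91 (1995).

\bibitem{JLR} S. Janson, T. \L uczak and A. Ruci\'nski, \emph{Random graphs},
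Wiley, 2000.

\bibitem{Po} A. D. Pollington, \emph{The Hausdorff dimension of a set of
normal numbers}, Pacific J. Math. 95 (1981).

\bibitem{RSV} J. Rousseau, B. Saussol and P. Varandas, \emph{Exponential law
for random subshifts of finite type}, Stochastic Process. Appl. 124 (2014).

\bibitem{RZ} Z. Rudnick and A. Zaharescu, \emph{The distribution of spacings
between fractional parts of lacunary sequences}, Forum Math. 14 (2002).

\bibitem{S1} W. M. Schmidt, \emph{On normal numbers}, Pacific J. Math. 10
(1960).

\bibitem{S2} W. M. Schmidt, \emph{\"Uber die Normalit\"at von Zahlen zu
verschiedenen Basen}, Acta Arith. 7 (1962).

\bibitem{SS} H. G. Senge and E. G. Straus, \emph{PV-numbers and sets of
multiplicity}, Period. Math. Hungar. 3 (1973).

\bibitem{St} C. L. Stewart, \emph{On the representation of an integer in two
different bases}, J. Reine Angew. Math. 319 (1980).

\bibitem{Ta} T. Tao, \emph{Almost all orbits of the Collatz map attain almost
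bounded values}, Forum Math. Pi 10 (2022).

\end{thebibliography}

\end{document}
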